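\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[paper=a4paper,margin=2.8cm]{geometry}
\usepackage{amssymb,amsmath,enumerate,hyperref}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\re}{\mathbb{R}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\pu}{{\mathbb{P}^1}}
\newcommand{\e}{\varepsilon}
\newcommand{\inv}{^{-1}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Bad}{\mathrm{Bad}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\rea}{Re}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem*{coro}{Corollary}
\numberwithin{equation}{section}

\title[Locally biholomorphic Julia sets]{Locally biholomorphic Julia sets\\ are algebraically related}
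\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a local biholomorphism between the Julia sets of two rational maps is always induced by an algebraic correspondence, unless these Julia sets are circles, arcs of circles or the whole sphere. For non-integrable maps, the same conclusion holds for any local biholomorphism which does not make the two measures of maximal entropy mutually singular. This solves a problem of Dujardin, Favre and Gauthier. It follows that two rational maps with the same non-smooth Julia set have the same measure of maximal entropy. The proof uses potential theory in attracting and parabolic basins, and iterated commutators near the boundary of rotation domains.
\end{abstract}

\maketitle

\section{Introduction}

The question of how far a rational map is determined by its Julia set goes back to the work of Fatou and Julia on commuting maps. It is well understood for polynomials \cite{BE,Bea}, whose Julia set determines the measure of maximal entropy. Levin and Przytycki \cite{LP} showed that, classical exceptions aside, two rational maps with the same measure of maximal entropy satisfy an algebraic relation. They obtained the same relation from the equality of the Julia sets when there are neither parabolic basins nor rotation domains. The general case has remained open; see the introduction of \cite{Du}.

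Dujardin, Favre and Gauthier \cite[Problem, \S 1]{DFG} asked a stronger, local question: does every local biholomorphism between two Julia sets, or between two measures of maximal entropy, come from an algebraic correspondence? In this article we answer it in the affirmative.

Let $f_1,f_2$ be rational maps of degrees $d_1,d_2\ge2$, with Julia sets $J_1,J_2$ and measures of maximal entropy $\mu_1,\mu_2$. As in \cite{DFG}, a map is \emph{integrable} if it is a monomial, Chebyshev or Latt\`es map, and a Julia set is \emph{smooth} if it is $\pu$, a circle or an arc of a circle. We write $\nu\propto\nu'$ for proportional measures. A holomorphic map $\sigma\colon U\to\pu$ is \emph{induced by an algebraic correspondence} if its graph is contained in an irreducible algebraic curve of $\pu\times\pu$ which is preperiodic under $(f_1^a,f_2^b)$ for some $a,b\geq1$.

Our main result is the following.

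\begin{theo}\label{thm:A}
Let $f_1$ and $f_2$ be rational maps of degree at least $2$ such that $J_1$ is not smooth. Let $U$ be a connected open set meeting $J_1$, and $\sigma\colon U\to\pu$ a holomorphic map such that $\sigma\inv(J_2)=J_1\cap U$.

Then $\sigma$ is induced by an algebraic correspondence. Moreover $d_1^a=d_2^b$ and $\sigma^*\mu_2\propto\mu_1$ on $U$.
\end{theo}

Taking $\sigma=\id$ removes the restriction on the Fatou components in \cite{LP}.

\begin{coro}
Two rational maps with the same non-smooth Julia set have the same measure of maximal entropy, and their degrees have a common power.
\end{coro}

When the Julia set is smooth one has to look at the measure. Here we obtain a dichotomy, which is valid for all Julia sets.

\begin{theo}\label{thm:B}
Let $f_1$ and $f_2$ be rational maps of degree at least $2$, with $f_1$ non-integrable. Let $\sigma\colon U\to\pu$ be a non-constant holomorphic map on a connected open set. Then either $\sigma^*\mu_2$ and $\mu_1$ are mutually singular on $U$, or all the conclusions of Theorem~\ref{thm:A} hold.
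\end{theo}

The hypotheses on $f_1$ cannot be dropped. For Theorem~\ref{thm:A} consider two Blaschke products of degrees $2$ and $3$ whose Julia set is the unit circle, and for Theorem~\ref{thm:B} see \cite[Remark~2.13]{DFG}.

Let us compare these statements with earlier work. The main theorem of \cite{DFG} assumes that $\sigma^*\mu_2$ has a density with respect to $\mu_1$ which is bounded above and below (and constant if $J_1$ is smooth), and that $\sigma$ sends a repelling periodic point to a preperiodic point. Ji and Xie \cite[Theorem~1.7]{JX} removed the last assumption and allowed any equivalent pair of non-atomic ergodic measures with positive exponents, still requiring $\sigma^*\mu_2\propto\mu_1$ in the smooth case. They proved Theorem~\ref{thm:A} when the non-conical points of one of the maps form a set of dimension zero \cite[Theorem~1.10]{JX}, and for polynomials whose Julia sets are disconnected or locally connected \cite[Corollary~1.16]{JX}. The latter result extends those of Luo \cite{Luo} and of \cite{DFG}. A related statement for invariant joinings is due to Bianchi and He \cite{BH}.

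As in \cite{LP,DFG,JX}, our basic tool is Levin's theorem \cite{Lev} that the local symmetries of a Julia set form a discrete set. These papers apply it after finding a point at which both dynamics expand small disks to a definite size, and their additional hypotheses serve to provide such a point. We work instead along the boundary of a Fatou component. In Section~\ref{sec:A}, Theorem~\ref{thm:A} is reduced to the study of a local symmetry of a single Julia set, which sends a piece of a fixed Fatou component $\Omega$ into $\Omega$.

When $\Omega$ is an attracting or parabolic basin, we show in Section~\ref{sec:basins} that expansion takes place at most points and most scales, as measured by the Green function. When $\Omega$ is a rotation domain no such expansion is available, and Section~\ref{sec:rotation} follows another route. If the symmetry is not affine in the angular coordinate, we combine it with the rotation to build two symmetries of a tiny disk which are close to the identity, and which together contradict Levin's theorem. The affine case is then settled by an algebraic argument. No regularity of $\partial\Omega$ is assumed. Theorem~\ref{thm:B} is proved in Section~\ref{sec:B}, through a version of Levin's theorem for maps which almost preserve the measure.

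\section{Local symmetries and algebraic correspondences}\label{sec:prelim}

\subsection{Notation and conventions}
We write $D(z,r)$ for Euclidean disks, $\dd=D(0,1)$, and $dA$ for the area. The notation $x\lesssim y$ means $x\le Cy$ for a constant $C$, and $x\asymp y$ means $x\lesssim y\lesssim x$. When a single map $f$ is considered, we write $d,J,\mu$ for its degree, Julia set and measure of maximal entropy. The local potentials of $\mu$ are H\"older continuous. Hence the mass of a disk is bounded by a power of its radius, and $\sigma^*\mu$ depends continuously on $\sigma$ for locally uniform convergence.

By a theorem of Fatou, the smoothness of $J$ is a local property (see \cite[\S2.2]{DFG}). If $J$ is not smooth then $f$ is not integrable and $J$ is nowhere dense. We refer to \cite{Mil} for the classical theory of Fatou components.

\subsection{Levin's theorem}
A \emph{symmetry} is a non-constant holomorphic map $\tau\colon U\to\pu$, defined on a connected open set meeting $J$, such that $\tau\inv(J)=J\cap U$.

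\begin{thm}[{Levin \cite{Lev}, see \cite[Theorem 2.1]{DFG}}]\label{thm:levin}
Let $f$ be non-integrable and let $\tau_n\colon U\to\pu$ be symmetries, with $\tau_n^*\mu\propto\mu$ if $J$ is smooth. If $(\tau_n)$ is normal and has no constant limit, then it takes only finitely many values.
\end{thm}

\begin{cor}[{\cite[Corollary 2.4]{DFG}}]\label{cor:finite}
Let $f$ be non-integrable and let $U$ be a connected open set meeting $J$. There are only finitely many holomorphic maps $\tau\colon U\to\pu$ such that $\tau^*\mu=c\mu$ for some $c\in[1,d]$.
\end{cor}

The next consequence uses the commutator technique of Ghys \cite{Gh} and Nakai \cite{Na}.

\begin{lem}\label{lem:commute}
Assume that $J$ is not smooth. Let $g$ be a symmetry fixing a point of $J$, which reads $g(z)=\lambda z$ in a coordinate ranging over $2\dd$, with $|\lambda|<1$ and $|\lambda-1|\le 1/100$. Then every symmetry $c$ on $\dd$ with $|c-\id|\le1/100$ commutes with $g$.
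\end{lem}

\begin{proof}
Fix $m$ with $1/8\le|\lambda|^m\le1/4$. Put $c_0=c$ and $c_{j+1}=g^{-m}\circ c_j\inv\circ g\inv\circ c_j\circ g^{m+1}$. Suppose that $|c_j-\id|\le\eta\le1/100$ on $\dd$. By the Cauchy estimates, $|\lambda\inv c_j(\lambda z)-c_j(z)|\le2|\lambda-1|\eta$ for $|z|\le1/4$, and $c_j\inv$ is defined and $2$-Lipschitz on $D(0,1/3)$. So $c_{j+1}$ is a symmetry on $\dd$, and $|c_{j+1}-\id|\le32|\lambda-1|\eta\le\eta/2$. By Theorem~\ref{thm:levin}, $c_j=\id$ for large $j$.

If $c_{j+1}=\id$ then $c_j$ commutes with $g$, so it is linear. If moreover $j\ge1$, then $c_j(0)=0$ forces $c_{j-1}(0)=0$, whence $c_j'(0)=1$ and $c_j=\id$. By descending induction $c_1=\id$.
\end{proof}

\subsection{A distortion lemma}\label{subs:distortion}
Assume that $J$ is not smooth, and choose the coordinate so that $J\subset\cc$. Let $S_0$ be the set of critical points of $f$ in $J$, and put
\[
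\delta(z)=\dist(z,J),\qquad \theta(z)=\frac{\delta(z)}{\min(1,\dist(z,S_0))}.
\]
There are $r_0,c\in(0,1)$ such that, for $0<\delta(z)\le r_0$, the map $f$ is finite and univalent on $D(z,c\,\delta(z)/\theta(z))$. By the Koebe theorems, after reducing $c$, if $\theta(z)\le c$ then the branch of $f\inv$ sending $f(z)$ to $z$ is univalent on $D(f(z),c\,\delta(f(z))/\theta(z))$. Such maps can be composed by means of a Denjoy-type estimate.

\begin{lem}\label{lem:denjoy}
There is a universal $\e_0>0$ with the following property. Let $z_0\in\cc\setminus J$ and $z_j=g_j(z_{j-1})$ for $1\le j\le n$, where $g_j\colon D(z_{j-1},\delta(z_{j-1})/\theta_j)\to\cc$ is a univalent symmetry. If $K\ge3$ and $K\sum\theta_j\le\e_0$, then $g=g_n\circ\dots\circ g_1$ is a univalent symmetry from $D(z_0,K\delta(z_0))$ into $D(z_n,2K\delta(z_n))$, and $|g'(z_0)|\delta(z_0)\ge\delta(z_n)/2$.
\end{lem}

\begin{proof}
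We show inductively that $h=g_j\circ\dots\circ g_1$ is defined on $D=D(z_0,K\delta(z_0))$, with $|\log(h'/h'(z_0))|\le CK(\theta_1+\dots+\theta_j)$. For small $\e_0$ this bound gives $|h'/h'(z_0)-1|\le1/10$. Then $h$ is a univalent symmetry which multiplies distances by a factor between $0.9|h'(z_0)|$ and $1.1|h'(z_0)|$, and $\delta(z_j)/\delta(z_0)$ lies in the same range. Thus $h(D)\subset D(z_j,2K\delta(z_j))$. On this disk the Koebe theorem gives $|\log(g_{j+1}'/g_{j+1}'(z_j))|\le CK\theta_{j+1}$, which completes the induction.
\end{proof}

\subsection{Algebraization}
We use a variant of a construction of Inou \cite{In}; see also \cite[\S2]{JX}. Let $\mathcal X$ be the set of irreducible germs of analytic curves in $\pu\times\pu$ which are neither horizontal nor vertical. With the Puiseux parameterizations as charts, $\mathcal X$ is a disjoint union of Riemann surfaces. It has two holomorphic projections $\pi_1,\pi_2\colon\mathcal X\to\pu$, and its compact components are the normalizations of algebraic curves. The finite maps $(f_1^m,f_2^n)$ induce commuting holomorphic maps $F_{m,n}\colon\mathcal X\to\mathcal X$ with finite fibers.

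Given a component $X$, let $X_{m,n}$ be the component containing $F_{m,n}(X)$. We call $X$ \emph{dynamical} if some $X_{m,n}$ is compact and invariant under some $F_{a,b}$ with $a,b\ge1$. This property holds for $X$ if and only if it holds for any given $X_{m,n}$. A non-constant holomorphic map $\sigma$ on a connected open set is \emph{dynamical} if the component containing the germs of its graph is. For symmetries of a single map $f$, we take $f_1=f_2=f$.

\begin{lem}\label{lem:dynamical}
If $\sigma$ is dynamical, then it satisfies the conclusions of Theorem~\ref{thm:A}.
\end{lem}

\begin{proof}
Let $Y=X_{m,n}$ be compact and invariant under $F=F_{a,b}$. The graph of $\sigma$ lies in an irreducible component $Z$ of the preimage under $(f_1^m,f_2^n)$ of the curve defined by $Y$. For large $k$ the component $X_{ka,kb}$ is an image of $Y$, so it is $F$-invariant, and $Z$ is preperiodic. The relations $\pi_1\circ F=f_1^a\circ\pi_1$ and $\pi_2\circ F=f_2^b\circ\pi_2$ give $\deg F=d_1^a=d_2^b$. The two probability measures $\pi_i^*\mu_i/\deg\pi_i$ on $Y$ have continuous potentials and satisfy $F^*\nu=(\deg F)\nu$, so they are equal. Pulling back to $U$ we get $\sigma^*\mu_2\propto\mu_1$.
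\end{proof}

\begin{lem}\label{lem:inou}
Assume that $J_1$ and $J_2$ are not smooth. Let $Y$ be a component of $\mathcal X$ which is neither compact nor hyperbolic, so that $Y\simeq\cc$ or $\cc^*$. If $Y$ is invariant under $F=F_{a,b}$ with $a,b\ge1$, then $F$ is an automorphism of $Y$.
\end{lem}

\begin{proof}
Having finite fibers, $F$ is a polynomial or a Laurent monomial. Suppose that it is not invertible. After replacing $F$ by $F^2$, each puncture of $Y$ is a superattracting fixed point, of local degree $k\ge2$ say. B\"ottcher's theorem gives a $2\pi i$-periodic covering $e$ of a neighborhood of this puncture by a half-plane $\{\rea w>R\}$, with $F(e(w))=e(kw)$. Put $\Phi=\pi_1\circ e$ and $E=\Phi\inv(J_1)$. Then $w\in E$ if and only if $kw\in E$, so $E$ is invariant under all the translations by $2\pi i/k^n$. If $E$ were non-empty, it would contain a point near which $\Phi$ is univalent, and these translations would contradict Theorem~\ref{thm:levin}. So $\pi_1$ omits $J_1$ near the puncture, and it extends meromorphically by Picard's theorem. The same holds for $\pi_2$. Hence $Y$ consists of germs of an algebraic curve and is compact, a contradiction.
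\end{proof}

We return to the setting of \S\ref{subs:distortion}. A point $z\in\cc\setminus J$ is \emph{$r$-good} if some iterate $f^n$ maps $D(z,3\delta(z))$ univalently into $\{\delta<1\}$, with $|(f^n)'(z)|\delta(z)\ge r$. The following is a form of the criterion of Ji and Xie on bi-conical points \cite{JX}.

\begin{prop}\label{prop:criterion}
Let $\tau\colon U\to\cc$ be a univalent symmetry and let $r>0$. Suppose that a non-preperiodic point $x\in J\cap U$ is a limit of points $z_k$ such that both $z_k$ and $\tau(z_k)$ are $r$-good. Then $\tau$ is dynamical.
\end{prop}

\begin{proof}
Let $m_k$ and $n_k$ be the times associated with $z_k$ and $\tau(z_k)$; they tend to infinity. Put $L_k(v)=z_k+\delta(z_k)v$. For large $k$ the maps $f^{m_k}\circ L_k$ and $f^{n_k}\circ\tau\circ L_k$ are univalent and uniformly bounded on $2\dd$, with derivatives at $0$ bounded below. Along a subsequence they converge to univalent maps $\psi_1,\psi_2$, and there is $v$ with $|v|=1$ and $\psi_1(v)\in J$. On a small disk about $\psi_1(v)$, the symmetries $f^{n_k}\circ\tau\circ f^{-m_k}$ converge to $h=\psi_2\circ\psi_1\inv$. By Theorem~\ref{thm:levin} we may assume that all of them equal $h$, and also that $m_k$ and $n_k$ increase strictly.

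The component $Y$ of the graph of $h$ is thus invariant under $F_k=F_{m_k-m_1,n_k-n_1}$. Let $\iota(z)\in Y$ be the image under $F_{m_1,n_1}$ of the germ of the graph of $\tau$ at $z$, and put $y_k=\iota(L_k(v))$. Then $y_k\to\iota(x)$, the points $F_k(y_k)$ converge in $Y$, and $F_k'(y_k)\to\infty$ because $\pi_1\circ F_k\circ\iota=f^{m_k}$. So $Y$ is not hyperbolic.

Suppose that $Y$ is not compact. By Lemma~\ref{lem:inou} the $F_k$ are automorphisms, and the above behavior excludes $Y\simeq\cc^*$. So they are commuting affine maps of $\cc$ whose derivatives tend to infinity. They have a common fixed point, which must be $\lim y_k=\iota(x)$. Then $f^{m_1}(x)$ is periodic, contrary to our assumption.
\end{proof}

\section{Attracting and parabolic basins}\label{sec:basins}

In this section and the next, $J$ is not smooth and we use the notation of \S\ref{subs:distortion}.

\begin{prop}\label{prop:basin}
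Let $\Omega$ be a fixed Fatou component which is an immediate basin of an attracting or parabolic point $q$. Let $\tau\colon U\to\cc$ be a univalent symmetry on a disk. If $V\cup\tau(V)\subset\Omega$ for some component $V$ of $U\setminus J$, then $\tau$ is dynamical.
\end{prop}

In the parabolic case we take $q=0$ and write $f(z)=z+cz^{p+1}+\cdots$ with $c\ne0$.

\subsection{Potential theory}
Let $\rho$ be the hyperbolic area of $\Omega$. The set $J$ is uniformly perfect \cite{MR}, and we use three standard consequences of this fact \cite{Po,An}.
\begin{enumerate}[(P1)]
\item There is $\beta>0$ such that if $v\ge0$ is subharmonic on $D(x,s)$, with $x\in J$ and $s\le 1$, and vanishes on $J$, then $v(z)\lesssim(|z-x|/s)^\beta\sup v$.
\item Hardy's inequality $\int v^2\delta^{-2}dA\lesssim\int|\nabla v|^2dA$ holds for Lipschitz functions $v$ with compact support in $\{0<\delta<1\}$.
\item We have $\rho\asymp\delta^{-2}dA$ on $\Omega\cap\{\delta<1\}$.
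\end{enumerate}
Let $G$ be the Green function of $\Omega$. Extended by zero outside $\Omega$, it is continuous and subharmonic off its pole. Fix $z_0\in\Omega$ and put $g=\min(1,G(\cdot,z_0))$. In this section, sums over preimages are taken in $\Omega$, with multiplicity. The map $f\colon\Omega\to\Omega$ is proper of degree at least $2$, so
\begin{equation}\label{eq:green}
\sum_{f(w)=y}G(w,z)=G(y,f(z)).
\end{equation}

\begin{lem}\label{lem:H}
There is a positive harmonic function $H$ on $\Omega\setminus\{q\}$ such that:
\begin{enumerate}[\rm(i)]
\item $\sum_{f(w)=y}H(w)=H(y)$;
\item $g\lesssim H$ and $g\lesssim H\circ f-H$;
\item extended by zero, $H$ is continuous and subharmonic near each point of $J\setminus\{q\}$.
\end{enumerate}
\end{lem}

\begin{proof}
In the attracting case take $H=G(\cdot,q)$. Then (i) and (iii) are clear. Both $H$ and $H\circ f-H$ are positive and superharmonic by \eqref{eq:green}, and (ii) follows from the minimum principle.

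In the parabolic case put $z_n=f^n(z_0)$, and let $H$ be a limit of a subsequence of $H_n=G(\cdot,z_n)/G(z_0,z_n)$. Since $|z_{n+1}-z_n|=o(\delta(z_n))$, Harnack's inequality gives $G(y,z_{n+1})/G(y,z_n)\to1$. So \eqref{eq:green} implies (i). Thus $H\circ f-H$ is positive and harmonic, and (ii) follows as before. By (P1), to obtain (iii) it suffices to show that for each small $s>0$,
\begin{equation}\label{eq:carleson}
G(z_n,z)\le C(s)\,G(z_n,z_0)\quad\text{for $|z|\ge2s$ and large $n$.}
\end{equation}
We use a box argument in the style of \cite{BB}. Let $C_\e$ be the union of the cones of half-angle $\e$ about the $p$ repelling directions. By the flower theorem, near $0$ the complement of $C_{\e/2}$ consists of one sector contained in $\Omega$ and $p-1$ sectors disjoint from $\Omega$. Apply Harnack's inequality along the attracting direction and then along circles. For $s\le s_\e$ we get $G(y,z_0)\ge c_\e|y|^M$ on $\Omega\cap\overline D(0,s)\setminus C_\e$, where $M$ does not depend on $\e$. Fix $\e$ so small that $\eta=p\e$ satisfies $2^M\eta<1$.

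Let $v=G(\cdot,z)$ and $D_k=D(0,2^{-k}s)$. Since $J$ is not polar, $v\le C$ on $\overline D_0$, uniformly in $|z|\ge2s$. We claim that $v\le C_kG(\cdot,z_0)+C\eta^k$ on $\overline D_k$, where
\[C_0=0,\qquad C_{k+1}=C_k+C\eta^kc_\e\inv(2^k/s)^M.\]
Indeed, if this holds for $k$, then the subharmonic function $(v-C_{k+1}G(\cdot,z_0))^+$ is at most $C\eta^k$ on $\partial D_k$ and vanishes on $\partial D_k\setminus C_\e$. The harmonic measure of $\partial D_k\cap C_\e$ in $D_k$ is at most $\eta$ on $\overline D_{k+1}$, which gives the claim for $k+1$. The $C_k$ are bounded, and $\eta^k\lesssim G(z_n,z_0)$ when $z_n\in D_k\setminus D_{k+1}$ and $n$ is large. This proves \eqref{eq:carleson}.
\end{proof}

\begin{lem}\label{lem:integrable}
Let $S\subset J$ be finite and non-empty, $A\ge1$, and $\Theta=\delta/\dist(\cdot,S)^A$. Let $v\ge0$ be continuous and subharmonic near $x\in J$, harmonic in $\Omega$ and zero outside $\Omega$. If $0<\eta<\min(1,\beta/A)$, then $v\,\Theta^\eta$ is $\rho$-integrable near $x$.
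\end{lem}

\begin{proof}
Put $\kappa=2/(2-\eta)>1$. The positive measure $\Delta(v^\kappa)$ dominates $\kappa(\kappa-1)v^{\kappa-2}|\nabla v|^2dA$ on $\{v>0\}$. Let $\chi$ be a standard cutoff function, equal to $1$ on $D(x,s)$ and supported in $D(x,2s)$. Apply (P2) to $\chi\cdot(v^{\kappa/2}-\e)^+$ and let $\e\to0$. Integrating by parts and using (P1), we obtain
\[
\int_{D(x,s)}\frac{v^\kappa}{\delta^2}\,dA\lesssim\int\chi^2\Delta(v^\kappa)+\int|\nabla\chi|^2v^\kappa\,dA\lesssim\sup_{D(x,2s)}v^\kappa\lesssim s^{\beta\kappa}.
\]
The exponent conjugate to $\kappa$ is $2/\eta$, so H\"older's inequality and (P3) give $\int_{D(x,s)}v\delta^\eta\rho\lesssim s^\beta$. Near $x$ we have $\Theta(z)\le\delta(z)|z-x|^{-A}$, and we conclude by summing over dyadic annuli.
\end{proof}

\subsection{Most points are good}

\begin{lem}\label{lem:good}
There exist $S,A$ as in Lemma~\ref{lem:integrable}, constants $\e_1,r_1>0$, and a set $N$, which is empty in the attracting case and a disk about $0$ in the parabolic case, with the following property. Let $r\le r_1$ and $W_r=\Omega\cap\{\delta<r\}\setminus N$. If $z\in\Omega$ satisfies
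\[
\delta(z)<r,\qquad\Theta(z)\le\e_1,\qquad\sum_{n\ge0}(\Theta\one_{W_r})(f^n(z))\le\e_1,
\]
then $z$ is $r/2$-good.
\end{lem}

\begin{proof}
Let $m$ be the first time at which $\delta(f^m(z))\ge r$. It is enough to show that $m$ is finite and that $\sum_{j<m}\theta(f^j(z))\lesssim\e_1$. Indeed $\delta(f^m(z))\lesssim r_1$, and Lemma~\ref{lem:denjoy} applies with $K=3$. In the attracting case this is clear, with $A=1$ and any $S\supset S_0$.

In the parabolic case $J$ is tangent to the repelling directions at $0$. So there are a small disk $N$ about $0$, on which $\theta\asymp\delta$, and $c_1,c_2>0$ such that
\[
|f(y)|\ge(1+c_1|y|^p)|y|\quad\text{and}\quad\delta(f(y))\le(1+c_2|y|^p)\delta(y)
\]
whenever $y\in N$ and $\delta(y)\le|y|^2$. Let $A_0=\max(p+1,c_2/c_1)$, and suppose that $y\in N$ satisfies $0<\delta(y)\le|y|^{A_0}$. As long as $y_j=f^j(y)$ stays in $N$, the ratio $\delta(y_j)/|y_j|^{A_0}$ does not increase, and $|y_{j+1}|-|y_j|\ge c_1|y_j|^{A_0}$. Therefore the orbit leaves $N$ at some first time $k$, and
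\begin{equation}\label{eq:passage}
\sum_{j<k}\theta(y_j)\lesssim\frac{\delta(y)}{|y|^{A_0}}\sum_{j<k}|y_j|^{A_0}\lesssim\frac{\delta(y)}{|y|^{A_0}}.
\end{equation}
Take $S=S_0\cup f\inv(0)$ and $A=dA_0$. Consider a passage of the orbit of $z$ through $N$, beginning at a point $y$ before time $m$. Either $y=z$, and then $\delta(y)/|y|^{A_0}\lesssim\Theta(z)$. Or $y=f(w)$ with $w\in W_r$; then $|y|\gtrsim\dist(w,S)^d$, so $\delta(y)/|y|^{A_0}\lesssim\Theta(w)$. For small $\e_1$, \eqref{eq:passage} thus applies to all these passages. Each of them is finite, whereas $f^n(z)\to0$, so $m<\infty$. Adding up \eqref{eq:passage} over the passages, and using $\theta\lesssim\Theta$ on $W_r$, we get the required bound.
\end{proof}

\begin{lem}\label{lem:most}
Let $\Bad_r$ be the set of points of $\Omega$ which are not $r$-good, and let $g_T=g\one_{\{g\ge e^{-T}\}}$. Then
\[\lim_{r\to0}\ \limsup_{T\to\infty}\ \frac1T\int_{\Bad_r}g_T\,\rho=0.\]
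\end{lem}

\begin{proof}
Reduce $r_1$ if necessary, so that $H$ is bounded on $W_{r_1}$. We first show that for $y\in W_{r_1}$ and $T\ge1$,
\begin{equation}\label{eq:transfer}
\sum_{n\ge0}\ \sum_{f^n(w)=y}g_T(w)\lesssim T\,H(y).
\end{equation}
By Lemma~\ref{lem:H}(ii), the term $n=0$ is $O(H(y))$, and for some $c>0$,
\[
g_T(w)\lesssim H(w)\,\log\frac{H(f(w))}{H(w)}\ \one_{\{H(w)\ge ce^{-T}\}}.
\]
By Lemma~\ref{lem:H}(i), the weights $H(y_{-n})/H(y)$ define a probability measure on the backward orbits $(y_{-n})$ of $y$ in $\Omega$. So the sum of the terms with $n\ge1$ is at most a constant times $H(y)$ times the expectation of
\[\sum_{n\ge1}\log\frac{H(y_{-n+1})}{H(y_{-n})}\ \one_{\{H(y_{-n})\ge ce^{-T}\}}.\]
As $H(y_{-n})$ decreases, this sum telescopes and is at most $\log^+(c\inv e^TH(y))\lesssim T$. This proves \eqref{eq:transfer}.

Let $Q$ be the closure in $\Omega$ of the union of the forward orbits of the critical points lying in $\Omega$, and let $\rho'$ be the hyperbolic area of $\Omega\setminus Q$. The map $f^n\colon\Omega\setminus f^{-n}(Q)\to\Omega\setminus Q$ is a covering, so $\rho\le(f^n)^*\rho'$. The set $Q$ accumulates only at $q$, so $\rho'\lesssim\delta^{-2}dA\lesssim\rho$ on $W_{r_1}$ if $r_1$ is small. Fix $\eta$ as in Lemma~\ref{lem:integrable} and put $\psi=\Theta^\eta\one_{W_r}$. Changing variables and using \eqref{eq:transfer}, we get
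\begin{equation}\label{eq:transfer2}
\int_\Omega\Big(\sum_{n\ge0}\psi\circ f^n\Big)g_T\,\rho\lesssim T\int_{W_r}H\,\Theta^\eta\rho .
\end{equation}
By Lemmas~\ref{lem:H}(iii) and~\ref{lem:integrable} the last integral is finite, hence it tends to $0$ with $r$.

Since $\eta<1$, Lemma~\ref{lem:good} shows that $\Bad_{r/2}$ is covered by the three sets
\[\{\delta\ge r\},\qquad\{\delta<r,\ \Theta>\e_1\},\qquad\Big\{\sum\psi\circ f^n>\e_1^\eta\Big\}.\]
The first has finite $g\rho$-measure because it is compact in $\Omega$. So does the second, by Lemma~\ref{lem:integrable} applied to $G(\cdot,z_0)$. The third is controlled by \eqref{eq:transfer2}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:basin}}
Let $v$ be the Green function of $V$ with a pole $z'$, extended by zero. On $U\setminus\{z'\}$ it is continuous and subharmonic, so $\Delta v$ is a positive measure without atoms, carried by $J$. This measure is not zero, since otherwise $v$ would be harmonic there and would attain its minimum on $J\cap U$.

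Let $U'$ be a small disk centered at a point of the support of $\Delta v$. On $U'\cap V$ we have $v<1$, $|\nabla v|\lesssim v/\delta$ and $\delta\circ\tau\asymp\delta$. We also have $v\le G(\cdot,z')$ and $v\le G(\tau(\cdot),\tau(z'))$, hence $v\lesssim g$ and $v\lesssim g\circ\tau$. The functions
\[v_T=\frac1T\int_{e^{-T}}^1\max(v,s)\frac{ds}s\]
converge uniformly to $v$ on $U'$. So $\Delta v$ is the weak limit on $U'$ of the measures
\[
\nu_T=\Delta v_T=\frac{|\nabla v|^2}{Tv}\one_{\{v>e^{-T}\}}\,dA .
\]
For large $T$, the above estimates and (P3) give $\nu_T\lesssim T\inv g_{2T}\,\rho$ and $\tau_*\nu_T\lesssim T\inv g_{2T}\,\rho$. By Lemma~\ref{lem:most}, if $r$ is small enough, the restrictions of the $\nu_T$ to the set of points $z$ such that $z$ and $\tau(z)$ are both $r$-good have a non-zero weak limit along a subsequence. This limit is dominated by $\Delta v$, so its support is an uncountable subset of $J$. The support therefore contains a non-preperiodic point, and Proposition~\ref{prop:criterion} applies.\qed

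\section{Rotation domains}\label{sec:rotation}

Let $\Omega$ be a fixed Siegel disk or Herman ring, and choose a component of $\partial\Omega$. We parameterize a thin invariant collar in $\Omega$ along this component by a $1$-periodic holomorphic map $\phi$ on a strip $\Sigma=\{0<\im u<h\}$. The map $\phi$ is univalent on $\Sigma/\zz$, we have $\delta(\phi(u))\to0$ as $\im u\to0$, and
\[f(\phi(u))=\phi(u+\alpha)\quad\text{with }\alpha\in\re\setminus\qq.\]
If $h$ is small, $\phi(\Sigma)$ is contained in $\{\delta<r_0\}$, and the Koebe theorems give
\begin{equation}\label{eq:koebe}
\delta(\phi(u))\asymp|\phi'(u)|\im u,\qquad\Big|\frac{\phi''(u)}{\phi'(u)}\Big|\le\frac4{\im u},\qquad|\log\phi'(u)|\lesssim\log\frac1{\im u},
\end{equation}
the last estimate being valid for bounded $\rea u$.

\begin{prop}\label{prop:rotation}
Let $\tau\colon U\to\cc$ be a univalent symmetry on a disk. If $V\cup\tau(V)\subset\phi(\Sigma)$ for some component $V$ of $U\setminus J$, then $\tau$ is dynamical.
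\end{prop}

Put $\widetilde V=\phi\inv(V)$. Its components are integer translates of one another. On $\widetilde V$ the equation $\phi\circ B=\tau\circ\phi$ defines locally a holomorphic function $B$, up to an additive integer. The functions $B'$ and $\im B$ are single-valued and periodic. Both $\phi$ and $\im B$ have finite Dirichlet integral over one period, since $\phi(\Sigma)$ and $\Sigma/\zz$ have finite area and $\tau$ is univalent.

\subsection{Boundary regularity}
Since $\partial\Omega$ may fail to be locally connected, $\widetilde V$ need not contain any half-disk centered on $\re$, and we cannot use the Schwarz reflection. We work instead in the tangential regions
\[\Gamma_A(\zeta)=\{u:\ \im u>|u-\zeta|^A\},\qquad\zeta\in\re,\ A>1,\]
which are star-shaped with respect to $\zeta$. The existence of limits in the next lemma is a simple case of \cite{NRS}.

\begin{lem}\label{lem:E}
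There is a set $E\subset\re$ of positive measure such that for all $\zeta\in E$ and $A>1$, the points of $\Gamma_A(\zeta)$ close to $\zeta$ belong to $\widetilde V$, and $\phi(u)$ tends to a point $\phi(\zeta)\in J\cap U$ as $u\to\zeta$ in $\Gamma_A(\zeta)$.
\end{lem}

\begin{proof}
Apply Lebesgue's differentiation theorem to the projection of $|\phi'|^2dA$ on $\re$. For almost every $\zeta$ we get $\int_{D(\zeta,r)\cap\Sigma}|\phi'|^2dA=O(r)$, hence $|\phi'(u)|\lesssim|u-\zeta|^{1/2}/\im u$. Integrate from $u\in\Gamma_A(\zeta)$ vertically up to the height $r=|u-\zeta|$, then along a segment to $\zeta$. This shows that $\phi(\zeta)$ exists and that $|\phi(u)-\phi(\zeta)|\lesssim Ar^{1/2}\log(1/r)$.

Let $\chi\in C_c^\infty(U)$ be equal to $1$ near a point of $\partial V\cap U$. The function $\psi=(\chi\circ\phi)\one_{\widetilde V}$ is smooth on $\Sigma$, with finite Dirichlet integral over one period. Let $E$ be the set of those $\zeta$ as above for which $\psi(\zeta+iy)\ne0$ for arbitrarily small $y>0$. For $\zeta\in E$ we have $\phi(\zeta)\in U$. So for small $r$ the connected set $\Gamma_A(\zeta)\cap D(\zeta,r)$ is mapped into $U\setminus J$. It meets $\widetilde V$, hence it lies in $\widetilde V$.

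If $E$ had measure zero, Hardy's inequality $\int\psi^2y^{-2}dy\le4\int|\partial_y\psi|^2dy$ would hold on almost every vertical line. By \eqref{eq:koebe} this would give $\int_V\chi^2\delta^{-2}dA<\infty$. But $V\cap\{\chi=1\}$ contains a disk whose boundary touches $J$, and $\delta^{-2}$ is not integrable on such a disk.
\end{proof}

\begin{lem}\label{lem:smooth}
For $\zeta\in E$ and $A>1$, the function $B$ and all its derivatives have real limits as $u\to\zeta$ in $\Gamma_A(\zeta)$. In particular $B$ has a real Taylor expansion of any order at $\zeta$ in $\Gamma_A(\zeta)$.
\end{lem}

\begin{proof}
Let $\chi\in C_c^\infty(U)$ be equal to $1$ near $\phi(\zeta)$, and let $\chi_0$ be a cutoff function with small support, equal to $1$ near $\zeta$. The function $v=\chi_0\cdot(\chi\circ\phi)\cdot\im B\cdot\one_{\widetilde V}$ is smooth on the upper half-plane. It tends to $0$ along $\re$ because $\tau$ is a symmetry. Its Laplacian $m$ is integrable, since $\im B$ is bounded and harmonic, and $\phi'$ and $\nabla\im B$ are square integrable. So $v$ is the Green potential of $m$. Near $\zeta$ in $\Gamma_A(\zeta)$ we have $v=\im B$, and differentiating the potential gives
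\begin{equation}\label{eq:cauchy}
B'(u)=-\frac1\pi\int\frac{m(w)\,\im w}{(u-w)(u-\bar w)}\,dA(w).
\end{equation}
The function $m$ vanishes near $\zeta$ in every region $\Gamma_{A'}(\zeta)$. Hence, where $m(w)\ne0$, we have $\im w\le C_{A'}|w-\zeta|^{A'}$ for every $A'$. For such $w$, and for $u\in\Gamma_A(\zeta)$ close to $\zeta$, it follows that
\[|u-\bar w|\ge|u-w|\gtrsim|w-\zeta|^A.\]
This is clear if $|u-\zeta|\le|w-\zeta|/2$, and otherwise $\im u\ge2^{-A}|w-\zeta|^A\ge2\im w$. Thus each derivative in $u$ of the integrand in \eqref{eq:cauchy} is bounded by a multiple of $|m|$. It is real for $u=\zeta$, and we conclude by dominated convergence. The limit of $B$ is real because $\im B\to0$.
\end{proof}

\subsection{The lift is affine}

\begin{prop}\label{prop:affine}
The function $B''$ vanishes identically on $\widetilde V$.
\end{prop}

\begin{proof}
Suppose not. By the Luzin--Privalov theorem, a non-zero holomorphic function cannot have the non-tangential limit $0$ on a set of positive measure. So there is $\zeta\in E$ with $B'(\zeta)\ne0$ and $B''(\zeta)\ne0$. We may assume that $\zeta=0$. Since $\im B>0$, we have $B'(0)>0$. Let $P$ be the real polynomial of degree at most $29$ such that $B(u)=P(u)+O(|u|^{30})$ in $\Gamma_{21}(0)$.

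The continued fraction of $\alpha$ provides a sequence of pairs $(n,\ell)$ with $n\to\infty$ and
\[0<\ell<1/n,\qquad\ell\equiv n\alpha\pmod1.\]
We shall work at the height $t=\ell^{20}$ above the interval $I=[0,\ell]$. We also fix a small universal constant $\e>0$, to be specified in Step~4. All implied constants below are independent of $\ell$ and of the point $x\in I$.

\medskip
\noindent{\bf Step 1:} words and their polynomial models.

Put $T(u)=u+\ell$ and $R=P\inv\circ T\circ P$. These maps are holomorphic in $(u,\ell)$ near $(0,0)$, and real for real arguments. We have $R=\id+\ell Y+O(\ell^2)$, where $Y=1/P'$ satisfies $Y'(0)\ne0$. A \emph{word} is a composition of the letters $T^{\pm1}$ and $R^{\pm1}$. Its \emph{prefixes} are the successive partial compositions, from the identity to the whole word.

We only use words of length $O(1/\ell)$ whose prefixes keep some point of $I$ within $O(\ell)$ of the origin. Each letter is $\id+O(\ell)$ on a fixed disk. So by the chain rule all prefixes $w$ of such a word are defined on $D(0,2\ell)$, where they satisfy
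\begin{equation}\label{eq:words}
|w|\lesssim\ell,\qquad|w'|\asymp1,\qquad|w''|\lesssim1.
\end{equation}
Let $\widehat w$ be obtained from $w$ by replacing $P$ by $B$. A rectangle $\{|\rea u|\le C\ell,\ t/C\le\im u\le Ct\}$ lies in $\Gamma_{21}(0)$ for small $\ell$. On it $B$ is injective and $B=P+O(\ell^{30})$. By Rouch\'e's theorem, $\widehat R^{\pm1}$ is thus well defined on such rectangles and equals $R^{\pm1}+O(\ell^{30})$. By induction on the length, for all prefixes $w$ and all $x\in I$,
\begin{equation}\label{eq:hat}
\widehat w=w+O(\ell^{29})\quad\text{and}\quad\im\widehat w\asymp t\quad\text{on }D(x+it,t/2).
\end{equation}
Note that $T$ and $\widehat R$ are lifts under $\phi$ of $f^n$ and $\tau\inv\circ f^n\circ\tau$.

\medskip
\noindent{\bf Step 2:} a tiny translation and a dilation.

For $1\le k\le21$ we construct a word $c_k$, whose sequence of letters does not depend on $\ell$, such that
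\[c_k=\id+\ell^kZ_k+O(\ell^{k+1})\quad\text{with }Z_k(0)\ne0.\]
Take $c_1=T$. If $L=\id+\ell W+O(\ell^2)$, then
\[L\inv c_k\inv Lc_k=\id+\ell^{k+1}(W'Z_k-WZ_k')+O(\ell^{k+2}).\]
We let $c_{k+1}$ be this commutator, with $L=T$ if $Z_k'(0)\ne0$ and $L=R$ otherwise. Put $c=c_{21}$ and $Z=Z_{21}(0)$.

One of the letters $R^{\pm1}$ has derivative $1-|Y'(0)|\ell+O(\ell^2)$ at points of size $O(\ell)$. Apply it $\lfloor\e/(|Y'(0)|\ell)\rfloor$ times, inserting each time $O(1)$ letters $T^{\pm1}$ to bring the orbit of $0$ back to $I$. We obtain a word $w_*$ with $w_*'=e^{-\e}+O(\ell)$ on $I$.

Given $x\in I$, we now correct $w_*$ by successive approximations, as in the Solovay--Kitaev algorithm, so that it almost fixes $x$. On real points of size $O(\ell)$, the word $c_k$ is a displacement by $\ell^k(Z_k(0)+O(\ell))$. So we can choose integers $j_1=O(1)$ and $j_2,\dots,j_{21}=O(1/\ell)$ such that along the word
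\[w_x=c_{21}^{j_{21}}\circ\dots\circ c_1^{j_1}\circ w_*\]
the following holds: the image of $x$ is within $O(\ell^k)$ of $x$ at the end of the $k$-th block, and also after each factor $c_{k+1}^{\pm1}$ of the next block. Each block has derivative $1+O(\ell)$. Hence $w_x(x)=x+O(\ell^{21})$ and $w_x'(x)=e^{-\e}+O(\ell)$. In the coordinate $v$ defined by $u=x+tv$, we deduce from \eqref{eq:words} and \eqref{eq:hat} that
\begin{equation}\label{eq:model}
\widehat w_x(v)=e^{-\e}v+O(\ell),\qquad\widehat c(v)=v+\ell Z+O(\ell^2)\qquad\text{on }D(i,1/2).
\end{equation}
These two maps do not commute, since
\begin{equation}\label{eq:noncommute}
\widehat w_x(\widehat c(i))-\widehat c(\widehat w_x(i))=(e^{-\e}-1)\ell Z+O(\ell^2).
\end{equation}

\medskip
\noindent{\bf Step 3:} extension across the Julia set.

Let $z=\phi(x+it)$. Near $z$, the maps $\widehat w_x$ and $\widehat c$ project to compositions $\mathbf w$ and $\mathbf c$ of $O(\ell^{-2})$ maps, each of which is $f$, a branch of $f\inv$, or $\tau^{\pm1}$. We claim that for $x\in I$ outside a set of measure $O(\ell^2)$, both $\mathbf w$ and $\mathbf c$ are univalent symmetries on $D(z,K\delta(z))$, with $K\asymp1/\ell$.

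The successive images of $z$ are of the form $\phi(u)$, with $u$ in a band $\{t/C\le\im u\le Ct\}$. Call a point $u$ of this band \emph{unsafe} if $\theta(\phi(u))>\ell^3$. By \eqref{eq:koebe}, $\theta\circ\phi$ varies by a bounded factor on $D(u,\frac12\im u)$. If $\Sigma_t$ is one period of the band $\{t/2C\le\im u\le2Ct\}$, then $\delta\ge t^{C'}$ on $\phi(\Sigma_t)$, so
\[
\int_{\Sigma_t}\theta(\phi(u))^2\,\frac{dA(u)}{t^2}\asymp\int_{\phi(\Sigma_t)}\frac{dA}{\min(1,\dist(\cdot,S_0))^2}\lesssim\log\frac1t.
\]
Therefore the real parts of the unsafe points are covered modulo $1$ by $O(\ell^{-7})$ intervals of length $t$. Let $\mathcal D$ be the set of real $y$, in a fixed small neighborhood of $0$, such that $y+j\alpha$ or $P(y)+j\alpha$ is within $C''t$ of one of these intervals for some $|j|\le n$. Here $C''$ is a large constant. The set $\mathcal D$ is covered by $O(\ell^{-8})$ intervals of length $t$.

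Suppose that no prefix of $w_x$ or of $c$ sends $x$ into $\mathcal D$. By \eqref{eq:words} and \eqref{eq:hat}, all the successive images of $z$ then satisfy $\delta\le\theta\le\ell^3$. The maps $\tau^{\pm1}$ are only applied near $\phi(0)$ and $\tau(\phi(0))$, where they are univalent on disks of a fixed radius. So Lemma~\ref{lem:denjoy} applies with $\sum\theta_j\lesssim\ell^{-2}\ell^3$, and gives the conclusion of the claim.

It remains to estimate the measure of the set of other points $x$. As $x$ varies, there are in total $O(\ell^{-10})$ prefixes which end in $w_*$ or in one of the first ten blocks. By \eqref{eq:words}, each of them sends a set of measure $O(\ell^{-8}t)$ into $\mathcal D$. This excludes a set of measure $O(\ell^2)$. Any other prefix of $w_x$, and any prefix of $c$, sends $x$ to a point $s(y)$, where $|y-x|\lesssim\ell^{10}$ and $s$ is one of the boundedly many prefixes of the words $c_k^{\pm1}$. If $s(y)\in\mathcal D$, then $x$ is within $O(\ell^{10})$ of $s\inv(\mathcal D)$. This excludes a set of measure $O(\ell^{-8}\ell^{10})$, and the claim is proved.

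\medskip
\noindent{\bf Step 4:} rescaling and conclusion.

By \eqref{eq:koebe}, the function $x\mapsto\rea\big(it\,\phi''(x+it)/\phi'(x+it)\big)$ is bounded by $4$, and its integral over $I$ is $O(t\log(1/t))=o(\ell)$. So it is at least $-1/2$ on a subset of $I$ of measure $\gtrsim\ell$. We choose $x$ in this subset and outside the exceptional set of Step~3.

Use the affine coordinate on the dynamical plane in which $\phi(x+tv)$ becomes a map $\Phi_\ell(v)$ with $\Phi_\ell(i)=0$ and $\Phi_\ell'(i)=1$. In this coordinate $\dist(0,J)\asymp1$. Along a subsequence, $\Phi_\ell$ converges to a univalent map $\Phi$ on $D(i,1)$, and $\rea(1+i\Phi''(i))\ge1/2$. The maps $\mathbf w$ and $\mathbf c$ are univalent on disks about $0$ whose radii tend to infinity, and \eqref{eq:model} determines the limits of their values and derivatives at $0$. By the Koebe theorem, locally uniformly on $\cc$, $\mathbf c$ tends to the identity and $\mathbf w$ tends to an affine map with derivative $\lambda=e^{-\e}\Phi'(e^{-\e}i)$. With a universal implied constant we have
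\[\log\lambda=-\e(1+i\Phi''(i))+O(\e^2).\]
So if $\e$ was chosen small enough, then $|\lambda|<1$ and $|\lambda-1|<1/100$.

For small $\ell$, the map $\mathbf w$ therefore has an attracting fixed point with multiplier close to $\lambda$. This point attracts a point of $J$, so it belongs to $J$. The normalized linearizing coordinates converge to a translation. By Lemma~\ref{lem:commute}, $\mathbf c$ commutes with $\mathbf w$ near the fixed point, hence also near $0$ by analytic continuation. This contradicts \eqref{eq:noncommute}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:rotation}}
By Proposition~\ref{prop:affine} and Lemma~\ref{lem:smooth}, there are $\kappa>0$ and $u_0\in\re$ such that $\tau(\phi(u))=\phi(\kappa u+u_0)$ on a component of $\widetilde V$. We choose the component, and reduce $E$ to a subset of positive measure, so that this component contains $\zeta+iy$ for all $\zeta\in E$ and small $y>0$.

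Given a real affine map $L$ of positive slope, let $X(L)$ be the component of $\mathcal X$ containing the germs of the curve $u\mapsto(\phi(u),\phi(L(u)))$. Say that $L$ \emph{extends} if $\pi_1(X(L))$ meets $J$. For $L(u)=\kappa u+u_0$, the component $X(L)$ is that of $\tau$, so $L$ extends.

\medskip
\noindent{\bf Step 1:} \emph{suppose that $L$ extends and has slope $\lambda$, and that there are non-zero reals $s_k\to0$ and positive integers $m_k,n_k$ with $s_k\equiv m_k\alpha$ and $\lambda s_k\equiv n_k\alpha$ modulo $1$. Then $X(L)$ is compact and dynamical, and $\lambda=1$.}

Indeed $F_k=F_{m_k,n_k}$ preserves $X(L)$ and acts on the parameter $u$ by the translation by $s_k$. So $F_k\to\id$ on an open subset of $X(L)$. Suppose that $X(L)$ is not compact. By Lemma~\ref{lem:inou}, either it is hyperbolic, or the $F_k$ are automorphisms of $\cc$ or $\cc^*$. In both cases $F_k\to\id$ on all of $X(L)$. Then $f^{m_k}\to\id$ near a point of $J$, which is impossible since $m_k\to\infty$. So $X(L)$ is compact. Comparing degrees as in Lemma~\ref{lem:dynamical} gives $m_k=n_k$. Thus $(\lambda-1)s_k\in\zz$, and $\lambda=1$.

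Such sequences always exist when the slope is $1$. So it only remains to prove that $\kappa=1$.

\medskip
\noindent{\bf Step 2:} \emph{if the translation by $s$ extends, then $s$ belongs to $W=\qq+\qq\alpha$.}

By Step~1 the rotation $\phi(u)\mapsto\phi(u+s)$ is an algebraic function, and hence so are its iterates. So the components $Y_k=X(u\mapsto u+ks)$ are compact. They are invariant under $F_{1,1}$. By the proof of Lemma~\ref{lem:dynamical}, every local branch $h$ of $\pi_2\circ\pi_1\inv$ on $Y_k$ satisfies $h^*\mu=C_k\mu$, where $C_k$ depends only on $k$.

Let $\gamma$ be the local branch of $f^{-e}$ fixing a repelling point of period $e$. Let $D$ be a disk in its linearization domain which meets $J$ and does not contain the fixed point. Given $k$, for large $m$ such a branch $h$ is defined on $\gamma^m(D)$, and there is $n\ge0$ with $C_kd^{n-em}\in[1,d]$. By Corollary~\ref{cor:finite}, the resulting map $f^n\circ h\circ\gamma^m$ on $D$ is the same for infinitely many $k$. Its component is the compact surface
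\[F_{em,n}(Y_k)=X\big(u\mapsto u+ks+(n-em)\alpha\big).\]
An algebraic curve contains only finitely many graphs over $\phi(\Sigma)$. Hence $(k-k')s\in\zz+\zz\alpha$ for some $k\ne k'$.

\medskip
\noindent{\bf Step 3:} conclusion.

Let $\ell\equiv n\alpha\pmod1$ with $n\ge1$. If $|\ell|$ is small, Steinhaus' theorem gives $\zeta\in E$ with $\zeta+\ell/\kappa\in E$. Then $\tau\inv\circ f^n\circ\tau$ is holomorphic near $\phi(\zeta)\in J$, and it sends $\phi(\zeta+iy)$ to $\phi(\zeta+iy+\ell/\kappa)$ for small $y>0$. So the translation by $\ell/\kappa$ extends, and $\ell/\kappa\in W$. These numbers $\ell$ span $W$ over $\qq$. Therefore multiplication by $\kappa$ is an automorphism of $W$.

Likewise $E-\kappa E$ has non-empty interior, so we can find $\zeta\in E$ and $\ell\equiv n\alpha\pmod 1$, with $n\ge1$, such that $\kappa\zeta+u_0+\ell\in E$. Considering $\tau\circ f^n\circ\tau$ near $\phi(\zeta)$, we see that some affine map of slope $\kappa^2$ extends.

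Write $\kappa^2\alpha=p\alpha+p'$ and $\kappa^2=q\alpha+q'$, where $p,p',q,q'$ are rational with common denominator $N\geq1$. The number $(p-q\alpha)\kappa^2=pq'-p'q$ is the determinant of the square of an automorphism of $W$, so $p-q\alpha>0$. Choose integers $i_k\to+\infty$ and $j_k$ such that $s_k=N(i_k\alpha+j_k)\to0$. Modulo $1$ we have $s_k\equiv Ni_k\alpha$ and $\kappa^2s_k\equiv n_k\alpha$, where
\[n_k=N(i_kp+j_kq)=Ni_k(p-q\alpha)+o(1)\]
is a positive integer for large $k$. Step~1 gives $\kappa^2=1$, so $\kappa=1$.\qed

\section{Local contractions and proof of Theorem~\ref{thm:A}}\label{sec:A}

\begin{prop}\label{prop:contraction}
Assume that $J$ is not smooth, and let $g\colon D\to D$ be a univalent symmetry of a disk into itself. Then some iterate $g^j$ with $j\geq1$ is dynamical.
\end{prop}

\begin{proof}
By Sullivan's theorem every Fatou component is preperiodic, and there are finitely many periodic ones. Replacing $f$ by an iterate, we assume that these are fixed. Let $V$ be a component of $D\setminus J$. For every $k\ge0$ there is $n_k$ such that $h_k=f^{n_k}\circ g^k$ maps $V$ into a fixed component $\Omega_k$. The set $\partial V\cap D$ is uncountable, because a countable closed set does not separate $D$, and $J\cap D$ is uncountable. So it contains a point $x$ which is not critical for any $h_k$.

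There are $k<k'$ such that $\Omega_k=\Omega_{k'}=\Omega$ and, if $\Omega$ is a Herman ring, such that $h_k(x)$ and $h_{k'}(x)$ lie in the same component of $\partial\Omega$. On a small disk $U$ about $h_k(x)$, the map $\tau=h_{k'}\circ h_k\inv$ is a univalent symmetry. A point of $V$ close to $x$ is sent by $h_k$ into a component $V'$ of $U\setminus J$ such that $V'\cup\tau(V')\subset\Omega$. If $\Omega$ is a rotation domain and $U$ is small enough, both sets lie in the same collar. By Proposition~\ref{prop:basin} or Proposition~\ref{prop:rotation}, $\tau$ is dynamical. Its graph is the image of a piece of the graph of $g^{k'-k}$ under $(f^{n_k},f^{n_{k'}})$, so $g^{k'-k}$ is dynamical too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The map $\sigma$ is not constant, and $J_2$ is not smooth. Let $X$ be the component of $\sigma$. By Lemma~\ref{lem:dynamical} it suffices to show that $X$ is dynamical, so we may shrink $U$ and assume that $\sigma$ is univalent.

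Let $p\in U$ be a repelling point of $f_1$ of period $e$, and let $\gamma$ be the local branch of $f_1^{-e}$ fixing $p$. As in \cite[Corollary~3.2]{DFG}, we consider the symmetry $g=\sigma\circ\gamma\circ\sigma\inv$ of $J_2$. It contracts a small disk $D$ about $\sigma(p)$. By Proposition~\ref{prop:contraction} and Lemma~\ref{lem:dynamical}, we have $(g^j)^*\mu_2=c\mu_2$ on $D$ for some $j\geq1$ and $c>0$. Since $\mu_2$ has no atoms, $c<1$.

Choose integers $n_k\to\infty$ with $d_2^{n_k}c^k\in[1,d_2]$. By Corollary~\ref{cor:finite}, the sequence $f_2^{n_k}\circ g^{jk}$ takes finitely many values. So for some $k<k'$ with $n_k<n_{k'}$ we have
\[f_2^{n_k}\circ\sigma\circ\gamma^{jk}=f_2^{n_{k'}}\circ\sigma\circ\gamma^{jk'}\quad\text{near }p.\]
Put $a=ej(k'-k)$ and $b=n_{k'}-n_k$, and let $\xi\in X$ be the germ of the graph of $\sigma$ at $p$. The above identity shows that for all large $m$ and $n$, the point $o=F_{m,n}(\xi)$ of $Y=X_{m,n}$ is fixed by $F=F_{a,b}$. In particular $Y$ is $F$-invariant. This fixed point is repelling, because $\pi_1\circ F=f_1^a\circ\pi_1$ and $\pi_1(o)$ belongs to the cycle of $p$. So $Y$ is not hyperbolic.

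Repeat the argument with a point $p'\in U$ in another repelling cycle. For large $m$ and $n$ we get a second map $F'=F_{a',b'}$ of the same surface $Y$, with a repelling fixed point $o'\ne o$. If $Y$ were not compact, $F$ and $F'$ would be automorphisms by Lemma~\ref{lem:inou}. But an automorphism of $\cc^*$ has no repelling fixed point, and two commuting affine maps of $\cc$ cannot have distinct repelling fixed points. So $Y$ is compact, and $X$ is dynamical.
\end{proof}

\section{Proof of Theorem~\ref{thm:B}}\label{sec:B}

In this section the Julia sets may be smooth. We write $\|\nu\|_O$ for the total variation of a measure $\nu$ on a set $O$.

\subsection{Inverse branches at every scale}
We first recall some classical facts (see \cite{Ly}). Take a small disk centered on $J$ which avoids the critical values of a high iterate of $f$, and identify it with $200\dd$. The set $\mathcal I_m$ of inverse branches of $f^m$ defined on this disk has at least $d^m/2$ elements. For $\gamma\in\mathcal I_m$ the diameter of $\gamma(100\dd)$ tends to $0$ uniformly as $m\to\infty$. Let $\nu_m$ be the measure giving the mass $d^{-m}$ to each point $\gamma(0)$, $\gamma\in\mathcal I_m$. Then $\nu_{m+k}\le d^{-k}(f^k)^*\nu_m$. So the masses of the $\nu_m$ decrease to some $c_0\ge1/2$, and the equidistribution of preimages yields
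\begin{equation}\label{eq:equidistribution}
\nu_m\to c_0\mu.
\end{equation}

Let $\mathcal B$ be the semigroup of inverse branches $\gamma\colon100\dd\to\frac12\dd$ of iterates of $f$. A branch of $f^{-m}$ has \emph{weight} $w(\gamma)=d^{-m}$, so that $\gamma^*\mu=w(\gamma)\mu$. We call a family of branches \emph{disjoint} if the sets $\gamma(\dd)$ are pairwise disjoint.

\begin{lem}\label{lem:scales}
For every $\e\in(0,1)$ there is a disjoint family $\mathcal B(\e)\subset\mathcal B$ of total weight $\gtrsim1$ whose elements satisfy $|\gamma'(0)|\asymp\e$. The constants do not depend on $\e$.
\end{lem}

\begin{proof}
For an integer $L\ge0$, let $\mathcal B_L$ be the set of $\gamma\in\mathcal B$ with $e^{-L-1}<|\gamma'(0)|\le e^{-L}$, and let $p(L)$ be its total weight. Suppose that $\gamma_1,\gamma_2\in\mathcal B_L$ and that $\gamma_1(\dd)$ meets $\gamma_2(\dd)$. By the Koebe theorem, $\gamma_1(\dd)\subset\gamma_2(100\dd)$ and conversely, so $w(\gamma_1)\asymp w(\gamma_2)$. Distinct branches of the same iterate have disjoint images. Hence, given $\gamma_1$, there are boundedly many such $\gamma_2$. So $\mathcal B_L$ is the union of a bounded number of disjoint families, and in particular $p(L)\lesssim1$.

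By \eqref{eq:equidistribution}, for large $m$ the branches of $f^{-m}$ in $\mathcal B$ have total weight $\gtrsim1$. They satisfy $-\log|\gamma'(0)|\lesssim m$. Therefore $\sum_{L\le T}p(L)\gtrsim T$ for large $T$, and for some $c>0$ the set $\mathcal L=\{L:p(L)\ge c\}$ has positive lower density. By Schnirelmann's theorem, every positive integer is a sum of a bounded number of elements of $\mathcal L\cup\{1\}$. Thus $\log(1/\e)=L_1+\dots+L_k+O(1)$, with $L_i\in\mathcal L$ and $1\le k\lesssim1$. Choose in each $\mathcal B_{L_i}$ a disjoint family of weight $\gtrsim1$, and let $\mathcal B(\e)$ consist of all the corresponding compositions $\gamma_1\circ\dots\circ\gamma_k$.
\end{proof}

\subsection{Levin's theorem in total variation}

\begin{prop}\label{prop:levinTV}
Let $f$ be non-integrable and let $O$ be a connected open set meeting $J$. Let $\tau_k\colon O\to\pu$ be holomorphic maps such that $\tau_k\to\id$ uniformly and $\|\tau_k^*\mu-\mu\|_O\to0$. Then $\tau_k=\id$ for large $k$.
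\end{prop}

\begin{proof}
After conjugating by an inverse branch we may assume that $O=4\dd$. Suppose that $\tau_k\ne\id$ along a subsequence. We shall use the identity
\begin{equation}\label{eq:TV}
\|(\gamma\inv\circ\tau\circ\gamma)^*\mu-\mu\|_\dd=w(\gamma)\inv\|\tau^*\mu-\mu\|_{\gamma(\dd)}.
\end{equation}
In a disjoint subfamily of $\mathcal B$ of weight $\gtrsim1$, there is always a branch for which the right-hand side is $\lesssim\|\tau^*\mu-\mu\|_\dd$.

Put $v=\tau_k-\id$, $\e=\sup_\dd|v|$ and $L=\log(1/\e)$. By the Poisson--Jensen formula, $v$ has $O(L)$ zeros $z_i$ in $3\dd$, and $|v'/v|\lesssim L+\sum|z-z_i|\inv$ on $\dd$. The branches $\gamma\in\mathcal B(\e^{1/2})$ such that $\gamma(0)$ is within $\e^{1/4}$ of a zero have total weight $O(L\e^\beta)$ for some $\beta>0$, and this tends to $0$. For the other branches, $|v|\asymp|v(\gamma(0))|$ on $\gamma(\dd)$. By \eqref{eq:TV}, conjugating by a suitable one of them gives a map $\widetilde\tau_k$ on $\dd$ such that
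\[\|\widetilde\tau_k^*\mu-\mu\|_\dd\to0\qquad\text{and}\qquad|\widetilde\tau_k-\id|\asymp\e_k\ \text{ on }\dd,\]
where $\e_k=|v(\gamma(0))|\,\e^{-1/2}$ is positive and tends to $0$.

Now fix a large number $M$, and conjugate $\widetilde\tau_k$ by a suitable element of $\mathcal B(M\e_k)$. The total variation still tends to $0$, and the displacement is now $\asymp1/M$ on $\dd$. Letting $k\to\infty$ along a subsequence, we obtain a holomorphic map $g_M$ on $\dd$ with $g_M^*\mu=\mu$ and $|g_M-\id|\asymp1/M$. The constants do not depend on $M$. As $M\to\infty$, these symmetries contradict Theorem~\ref{thm:levin}.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:B}}
Assume that $\nu=\sigma^*\mu_2$ and $\mu_1$ are not mutually singular. By the Besicovitch differentiation theorem, there are $x\in J_1\cap U$ and a number $h>0$ such that
\[\|\nu-h\mu_1\|_{D(x,r)}=o\big(\mu_1(D(x,r))\big)\quad\text{as }r\to0.\]
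Apply \eqref{eq:equidistribution} to $f_1$. For fixed $r$ and large $m$, the branches $\gamma\in\mathcal I_m$ with $\gamma(\dd)\subset D(x,r)$ form a disjoint family of weight at least $\mu_1(D(x,r))/4$. So there are $m_k\to\infty$ and $\gamma_k\in\mathcal I_{m_k}$ such that $d_1^{m_k}\|\nu-h\mu_1\|_{\gamma_k(\dd)}\to0$. Choose $n_k\ge0$ with $hd_2^{n_k}d_1^{-m_k}\in[1,d_2]$. We may assume that these numbers converge to some $c$. The maps $\sigma_k=f_2^{n_k}\circ\sigma\circ\gamma_k$ then satisfy
\[\|\sigma_k^*\mu_2-c\mu_1\|_\dd\to0.\]

As in \cite[Lemma~2.3]{DFG}, the family $(\sigma_k)$ is normal. Indeed, otherwise Zalcman's lemma would give disks shrinking to a point whose $\sigma_k^*\mu_2$-measures are bounded below, whereas $\mu_1$ has no atoms. A limit $s$ of a subsequence satisfies $s^*\mu_2=c\mu_1$, so it is not constant. On a small disk about a point of $J_1$ where $s$ is univalent, the maps $\tau_k=s\inv\circ\sigma_k$ tend to the identity, and $\tau_k^*\mu_1=c\inv\sigma_k^*\mu_2$ tends to $\mu_1$ in total variation. By Proposition~\ref{prop:levinTV}, $\sigma_k=s$ for large $k$ in the subsequence.

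Thus $\sigma^*\mu_2\propto\mu_1$ on $\gamma_k(\dd)$. This set contains a small disk centered on $J_1$ on which $\sigma$ is univalent. By a theorem of Ji and Xie \cite[Theorem~1.7]{JX}, when $f_1$ is non-integrable, a univalent map on such a disk with $\sigma^*\mu_2\propto\mu_1$ is induced by an algebraic correspondence. Hence the component of $\sigma$ is dynamical, and Lemma~\ref{lem:dynamical} gives the conclusion on all of $U$.\qed

\end{document}
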